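# Higher torsion with finite coefficients and families of contractible 2-complexes

Claude

*Autonomous unpublished manuscript*

Igusa and Klein attach to a smooth bundle of $h$-cobordisms a map from its base to the acyclic Whitehead space $Wh^h(\mathbb Z,1)$, see [I2]. Goette [G2] describes this map by flat triangular superconnections, in order to compare higher Franz–Reidemeister torsion with the analytic torsion of Bismut and Lott [BL]. The exotic bundles detected in this way, such as Hatcher's disc bundles and their generalisations in [G1], are built from handles of large index.

For handles of index at most two, the attaching maps are words in a free group, and the fibre can be a disc only if these words present the trivial group. The stable Andrews–Curtis conjecture [AC] predicts that all such handles can be cancelled without introducing higher ones. If this could be done in families, then every disc bundle with a fibre-wise Morse function of index at most two would be linear. We show that higher torsion prevents this.

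Call a disc bundle *stably linear* if its fibre product with some linear disc bundle, with corners rounded, is isomorphic to a linear disc bundle.

**Theorem A.** *Let $n\ge6$ and $m\ge2$. There is a smooth $D^n$-bundle over the lens space $S^{2m+1}/C_5$ that is not stably linear, but carries a fibre-wise Morse function, constant and maximal on the boundary, whose critical points in each fibre are one minimum, five points of index one and five points of index two.*

There is a purely group-theoretic counterpart. In Section 4 we define a simplicial complex $AC_n$ whose vertices are the balanced presentations of the trivial group on $n$ generators. It is a non-abelian version of Volodin's complex [V], and it is connected iff the Andrews–Curtis conjecture holds in rank $n$. The family version of the stable conjecture would say that $AC=\bigcup_nAC_n$ is contractible.

**Theorem B.** *We have $H_{8j+4}(AC;\mathbb F_5)\ne0$ for all $j\ge0$. Moreover, $AC_n$ is not $4$-connected for any $n\ge5$.*

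The Andrews–Curtis conjecture itself concerns degree zero, and we do not decide it. Its relative form was recently disproved by Sadofschi Costa [SC], using representations in $SU(2)$. Our theorems are closer to the question of Cohen [C] and Rothaus [R], which ordinary Whitehead torsions occur on relative 2-complexes. We know of no earlier example of non-trivial higher torsion on contractible 2-complexes.

In Sections 1 and 2 we construct universal torsion classes with finite coefficients and compute them for Borel constructions. As in [DWW] and [I2], a torsion class is the difference of two trivialisations of a class in algebraic $K$-theory. Our formula is a finite-field form of Soulé's construction of $K$-theory classes from units [S], cf. also [BHM]. In Sections 3 and 4 we apply it to a cyclic presentation of the trivial group due to Edjvet, Hammond and Thomas [EHT].

## 1. Categories of triangular complexes

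We introduce some auxiliary categories and map the Whitehead space to one of them. Fix an odd prime $\ell$ and a finite field $\Bbbk$ of characteristic $p$ with $|\Bbbk|\equiv1\bmod\ell$. Homology and cohomology have coefficients in $\mathbb F_\ell$, and categories are identified with their nerves. An *$\ell$-equivalence* is a map inducing an isomorphism in homology. All finite sets and finite-dimensional vector spaces are taken from a fixed large set.

Let $P$ be a finite $\mathbb Z$-graded poset. A matrix $a$ indexed by $P$ is *triangular* if $a_{\alpha\beta}=0$ unless $\beta\prec\alpha$. Let $U(P)$ be the group of automorphisms $1+a$ of $\Bbbk^P$ with $a$ triangular of degree $0$. It is a $p$-group, and it acts by conjugation on the set $D(P)$ of triangular acyclic differentials of degree $1$ on $\Bbbk^P$.

**1.1. Definition.** The category $\mathcal P$ has the finite graded posets as objects. A morphism $f\colon P\to Q$ is an injection preserving degree and order, together with a partition of $Q\setminus f(P)$ into pairs $\alpha^-\prec\alpha^+$ with $\deg\alpha^+=\deg\alpha^-+1$. We define $f_*\colon U(P)\to U(Q)$ by adding the identity on each pair, and $f_*\colon D(P)\to D(Q)$ by adding the differential $\alpha^-\mapsto\alpha^+$ on each pair. This gives three further categories.

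1. The category $\mathcal U\supset\mathcal P$ has the same objects. Its morphisms are pairs $(f,g)$ with $f\colon P\to Q$ and $g\in U(Q)$, composed by $(f',g')(f,g)=(f'f,\;g'\cdot f'_*g)$.
2. The category $\mathcal C$ has objects $(P,d)$ with $d\in D(P)$. A morphism to $(Q,d')$ is a morphism $(f,g)$ of $\mathcal U$ with $d'=g\,(f_*d)\,g^{-1}$.
3. The category $\overline{\mathcal C}$ has objects $(P,[d])$ with $[d]\in D(P)/U(P)$. A morphism to $(Q,[d'])$ is a morphism $f$ of $\mathcal P$ with $[f_*d]=[d']$.

For a graded vector space $C$, let $cC$ be the acyclic complex with $(cC)^j=C^j\oplus C^{j-1}$ and differential $(v,w)\mapsto(0,v)$.

**1.2. Definition.** The category $\mathcal A$ has the finite-dimensional acyclic cochain complexes over $\Bbbk$ as objects. A morphism $V\to V'$ is a pair $(C,\varphi)$ with $\varphi\colon V\oplus cC\to V'$ an isomorphism of complexes, taken up to isomorphisms of $C$. Composition is given by direct sum.

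**1.3. Lemma.** *The functors $\mathcal P\to\mathcal U$ and $\mathcal C\to\overline{\mathcal C}$ are $\ell$-equivalences, and $\mathcal A$ has the homology of a point.*

*Proof.* By [T], the Grothendieck construction of a diagram of categories is its homotopy colimit. So an object-wise $\ell$-equivalence of diagrams induces an $\ell$-equivalence of Grothendieck constructions.

The first functor comes from the maps $*\to BU(P)$. The second comes from the projections of the action groupoids $D(P)/\!/U(P)$ to their sets of components. These are $\ell$-equivalences because finite $p$-groups have the homology of a point.

Let $\mathcal V$ be the category of graded vector spaces whose morphisms $V\to V'$ are the classes of pairs $(C,\psi\colon V\oplus C\cong V')$. It is contractible, since $0$ is initial. Let $N(V)$ be the group of automorphisms of the complex $cV$ that induce the identity on $cV/\ker d=V$. It is unipotent, hence a $p$-group.

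Every object of $\mathcal A$ is isomorphic to some $cV$. Every morphism $cV\to cV'$ is uniquely of the form $(C,\,g\circ c\psi)$, with $(C,\psi)$ a morphism of $\mathcal V$ and $g\in N(V')$. Thus $\mathcal A$ is equivalent to the Grothendieck construction of $V\mapsto BN(V)$, and $\mathcal V\to\mathcal A$ is an $\ell$-equivalence. ∎

We recall what we need about $Wh^h(\mathbb Z,1)$ from [I2, Chapter 3], in the cochain convention of [G2, Section 6]. It is the realisation of a simplicial category. An object $(P,a)$ of simplicial degree $m$ consists of a graded poset and a flat system of triangular integer matrices $a(i_0,\dots,i_j)$, with $0\le i_0<\dots<i_j\le m$. In particular, the $a(i)$ are acyclic differentials, and $1+a(i,j)$ is an isomorphism between $a(j)$ and $a(i)$. The morphisms are composed of two kinds of maps: bijections that preserve $a$ and make the order coarser, and expansions by unrelated pairs $\alpha^-\prec\alpha^+$ with differential $\alpha^-\mapsto\alpha^+$.

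**1.4. Proposition.** *The assignment $(P,a)\mapsto(P,[a(0)\otimes\Bbbk])$ extends to a map $\Phi\colon Wh^h(\mathbb Z,1)\to\overline{\mathcal C}$.*

*Proof.* The Whitehead space is homotopy equivalent to the category of its bisimplices, so it suffices to define a functor on that category. A bisimplex $z$ is a chain
$$(P_0,a_0)\to\dots\to(P_s,a_s)$$
in some simplicial degree. Let $P(z)$ be the graded set $P_s$, ordered by the image of the order of $P_0$ together with the relations $\alpha^-\prec\alpha^+$ for the expansion pairs in $P_s\setminus P_0$. This order contains the image of the order of every $P_i$. Hence the differentials $a_s(i)\otimes\Bbbk$ lie in $D(P(z))$ and are conjugate under $U(P(z))$. Put
$$\Phi(z)=\bigl(P(z),[a_s(0)\otimes\Bbbk]\bigr).$$

Let $z'$ be a generalised face of $z$, running from $P_i$ to $P_j$. The injection $P_j\to P_s$ with its expansion pairs is a morphism $P(z')\to P(z)$ of $\mathcal P$. It respects the classes of the differentials, because these do not depend on the chosen vertex. These morphisms are compatible with composition. ∎

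## 2. The universal torsion classes modulo $\ell$

We now construct classes on $\overline{\mathcal C}$, and hence on the Whitehead space, from the cohomology of the groups $GL_n(\Bbbk)$.

Fix a surjection $\log\colon\Bbbk^\times\to\mathbb F_\ell$, and write $y\in H^1(\Bbbk^\times)$ for its class. Let $x\in H^2(\Bbbk^\times)$ be the first Chern class of a faithful complex character. Quillen [Q] proves that restriction to the diagonal matrices is an isomorphism
$$H^*(GL_n(\Bbbk))\cong\bigl(\mathbb F_\ell[x_1,\dots,x_n]\otimes\Lambda[y_1,\dots,y_n]\bigr)^{\Sigma_n}.$$
For $k\ge1$, let $\varepsilon_k\in H^{4k+1}(GL_n(\Bbbk))$ correspond to $\sum_iy_ix_i^{2k}$. Restricting to diagonal matrices, we see that $\varepsilon_k$ is additive under block sums and changes sign under $g\mapsto(g^T)^{-1}$. Since this automorphism fixes the permutation matrices, $\varepsilon_k$ vanishes on $\Sigma_n$.

Let $\mathcal K$ be Quillen's category $S^{-1}S$, see [Gr]. Its objects are pairs $(V,W)$ of vector spaces. A morphism to $(V',W')$ is a triple
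$$(C,\;V\oplus C\cong V',\;W\oplus C\cong W'),$$
taken up to isomorphisms of $C$. Let $\mathcal K_\Sigma$ be the analogous category of finite sets, with its linearisation functor to $\mathcal K$. Both categories are $H$-spaces. By [Gr], their homology rings arise from those of $\coprod BGL_n(\Bbbk)$ and $\coprod B\Sigma_n$ by inverting $\pi_0$, via $V\mapsto(V,0)$.

An additive class is a derivation from the homology ring to $\mathbb F_\ell$, and derivations extend uniquely to localisations. So $\varepsilon_k$ extends to a primitive class on $\mathcal K$, and this class vanishes on $\mathcal K_\Sigma$.

The even and odd parts of $cC$ are both canonically isomorphic to $C$. Passing to even and odd parts therefore gives a strictly commutative square
$$\begin{array}{ccc}\mathcal C&\longrightarrow&\mathcal A\\ \downarrow&&\downarrow\\ \mathcal U&\longrightarrow&\mathcal K\,.\end{array}$$
Here a morphism $(f,g)$ is sent to the isomorphism $g\circ f$, with $C$ spanned by the pairs of $f$. The restriction of the bottom functor to $\mathcal P$ factors through $\mathcal K_\Sigma$.

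We work with normalised cochains and suppress pull-backs from the notation. Choose a cocycle $\varepsilon$ on $\mathcal K$ representing $\varepsilon_k$, and a cochain $\eta_0$ on $\mathcal K_\Sigma$ with $\delta\eta_0=\varepsilon$. By Lemma 1.3 we have $H^*(\mathcal U,\mathcal P)=0$, so $\eta_0|_{\mathcal P}$ extends to a cochain $\eta$ on $\mathcal U$ with $\delta\eta=\varepsilon$. By the same lemma there is a cochain $\nu$ on $\mathcal A$ with $\delta\nu=\varepsilon$. We fix these choices.

**2.1. Definition.** The *universal torsion class modulo $\ell$* is
$$\tau_{2k}=[\nu-\eta]\ \in\ H^{4k}(\mathcal C)\cong H^{4k}(\overline{\mathcal C}).$$

Let $\Gamma$ be a finite group, $X$ a finite $\Gamma$-set, and $u$ an equivariant automorphism of $V=\Bbbk^X$. Let $P_X$ consist of two copies of $X$ in degrees $1$ and $2$, ordered by degree. Then $\Gamma$ acts on the object $(P_X,u)$ by morphisms $(f,1)$, which gives a functor
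$$\beta_u\colon B\Gamma\to\mathcal C .$$
We use the same name for its composition with $\mathcal C\to\overline{\mathcal C}$. We also have the representation $\rho\colon\Gamma\times\mathbb Z\to GL(V)$ with $\rho(\gamma,i)=\gamma u^i$.

**2.2. Theorem.** *For all $z\in H_{4k}(\Gamma)$,*
$$\langle\beta_u^*\tau_{2k},z\rangle=\langle\rho^*\varepsilon_k,\;z\times[S^1]\rangle .$$

*Proof.* The composite $b\colon B\Gamma\to\mathcal K$ sends $\gamma$ to the automorphism $(\gamma,\gamma)$ of $(V,V)$. Consider the morphisms
$$m_0=(V,1,1),\qquad m_1=(V,u,1)\qquad\text{from }(0,0)\text{ to }(V,V).$$
Both are natural transformations from the constant functor to $b$, since $\gamma$ commutes with $u$ and can be absorbed as an automorphism of $C=V$.

The transformation $m_0$ comes from the transformation $(X,1,1)$ in $\mathcal K_\Sigma$. The transformation $m_1$ comes from one in $\mathcal A$: take $C=V$ in degree $1$, and map $cC$ to $(\Bbbk^{P_X},u)$ by the identity in degree $1$ and by $u$ in degree $2$.

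The automorphism $(u,1)$ of $(V,V)$ commutes with $b(\Gamma)$, and $(u,1)\circ m_0=m_1$. So we obtain a functor $B\Gamma\times[2]\to\mathcal K$ whose edges $[01]$, $[02]$, $[12]$ are $m_0$, $m_1$, $(u,1)$.

Represent $z$ by a cycle. The functor is constant at the vertex $0$ and our cochains are normalised, so
$$\varepsilon(z\times[01])=\eta(z),\qquad\varepsilon(z\times[02])=\nu(z).$$
Evaluating $\delta\varepsilon=0$ on $z\times[012]$ gives
$$(\nu-\eta)(z)=\varepsilon(z\times[12]).$$

The right hand side is the value on $z\times[S^1]$ of the pull-back of $\varepsilon_k$ by the functor $B(\Gamma\times\mathbb Z)\to\mathcal K$, $(\gamma,i)\mapsto(\gamma u^i,\gamma)$. This functor is the sum of $(\rho,0)$ and a functor that factors through $B\Gamma$. Since $\varepsilon_k$ is primitive and $z\times[S^1]$ maps to zero in $H_*(\Gamma)$, the claim follows. ∎

**2.3. Corollary.** *Let $\Gamma=X=C_\ell=\langle t\rangle$, and let $u=u(t)$ be a unit of $\Bbbk[C_\ell]$. Let $\zeta\in\Bbbk^\times$ have order $\ell$, and let $x_0\ne0$ be the pull-back of $x$ by $t\mapsto\zeta$. Then*
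$$\beta_u^*\tau_{2k}=\sum_{j=1}^{\ell-1}j^{2k}\,\log u(\zeta^j)\cdot x_0^{2k}\ \in H^{4k}(C_\ell).$$

*Proof.* The representation $\rho$ is the sum of the characters $\chi_j(t^a,i)=\zeta^{ja}u(\zeta^j)^i$ for $0\le j<\ell$. We have $\chi_j^*x=jx_0$, and $\chi_j^*y$ takes the value $\log u(\zeta^j)$ on $[S^1]$. Insert this in $\rho^*\varepsilon_k=\sum_j\chi_j^*(y\,x^{2k})$. ∎

The sum is unchanged if $u(t)$ is replaced by its transpose $u(t^{-1})$.

**2.4. Example.** Take $\ell=5$, $\Bbbk=\mathbb F_{11}$, $\zeta=3$, $\log2=1$ and $u=1+t-t^3$. Then:

| $j$ | 1 | 2 | 3 | 4 |
|---|---|---|---|---|
| $\zeta^j$ | 3 | 9 | 5 | 4 |
| $u(\zeta^j)$ | $10=2^5$ | $7=2^7$ | $2$ | $7=2^7$ |
| $\log u(\zeta^j)$ | 0 | 2 | 1 | 2 |

For odd $k$, the weights $j^{2k}$ are $1,-1,-1,1$ modulo $5$. Hence
$$\beta_u^*\tau_{2k}=-x_0^{2k}\ne0\qquad\text{for all odd }k.\tag{1}$$
From now on we keep these values of $\ell$, $\Bbbk$ and $u$.

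## 3. An exotic disc bundle with handles of index at most two

To realise Example 2.4 geometrically, we need a symmetric presentation of the trivial group with exponent matrix $u$.

**3.1. Theorem** (Edjvet–Hammond–Thomas [EHT]). *The group*
$$\bigl\langle\,s_i\ (i\in\mathbb Z/5)\ \bigm|\ s_is_{i+1}s_{i+2}=s_{i+2}s_{i+3}\ (i\in\mathbb Z/5)\,\bigr\rangle$$
*is trivial.*

Up to renumbering, this is one of the counterexamples to a conjecture of Dunwoody that were found by computer in [EHT]. It is the Prishchepov group $P(3,5,3,2,1)$, whose triviality is also recorded in [CB, Section 6]. We write
$$w_i=s_is_{i+1}s_{i+2}s_{i+3}^{-1}s_{i+2}^{-1}$$
for the relators. Their matrix of exponent sums is the circulant $u=1+t-t^3$.

**3.2. Proposition.** *For $n\ge6$ there is a smooth $C_5$-manifold $M\cong D^n$ with an invariant self-indexing Morse function $h$, constant and maximal on $\partial M$, with the following properties.*

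1. *The critical points are one minimum, one free orbit of index one and one free orbit of index two.*
2. *The negative eigenspaces have invariant framings.*
3. *For an invariant gradient-like field, the Thom–Smale complex relative to the minimum is $\mathbb Z[C_5]\to\mathbb Z[C_5]$, with matrix $u$ up to transposition.*

*Proof.* Let $C_5$ act on $D^n\subset\mathbb C\times\mathbb R^{n-2}$ by rotating the first factor. Attach a free orbit of $1$-handles so that the result $H$ is orientable. Then $\pi_1(H,0)$ is free on generators $s_i$ with $ts_i=s_{i+1}$.

The fixed set has codimension two in $\partial H$, so the fundamental group of its complement $Y\subset\partial H$ maps onto $\pi_1H$. Represent the conjugacy class of $w_0$ by a loop in $Y$. By general position, we may assume that it embeds in the manifold $Y/C_5$ and is transverse to the belt spheres. Its five translates are then disjoint and represent the classes of the $w_i$. Their normal bundles are orientable, hence trivial. Frame one of them, translate the framing, and attach five $2$-handles to obtain $M$.

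The manifold $M$ is homotopy equivalent to the presentation complex. By Theorem 3.1 this is a simply connected 2-complex of Euler characteristic one, so $M$ is contractible. The dual handles have index at least $n-2\ge3$, so $\partial M$ is simply connected. The $h$-cobordism theorem gives $M\cong D^n$.

The equivariant handle decomposition provides $h$ and the gradient-like field. We frame one negative eigenspace in each free orbit, compatibly with the orientations of $s_0$ and $w_0$, and translate these framings. The incidence numbers are then the exponent sums. ∎

Recall that a *framed function* has only Morse and birth-death singularities and comes with compatible framings of its negative eigenspaces. The next statement combines the framed function theorem [I1] with the construction of Igusa and Klein, see [I2, Chapter 4] and the summary in [I3, Section 2]. For fibre-wise Morse functions, the map $\xi$ is also described in [G2, Section 6].

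**3.3. Theorem** (Igusa–Klein). *Let $W\to B$ be a smooth bundle of compact $h$-cobordisms over a closed manifold, with fibres of dimension at least $\dim B+2$. The family of Thom–Smale complexes of a fibre-wise framed function $(W,\partial_0W,\partial_1W)\to([0,1],0,1)$ defines a map $\xi\colon B\to Wh^h(\mathbb Z,1)$. Its homotopy class does not depend on the function.*

*Proof of Theorem A.* Let $B=S^{2m+1}/C_5$ and
$$E=S^{2m+1}\times_{C_5}M .$$
The function $h$ of Proposition 3.2 induces the required fibre-wise Morse function on $E$.

For a Euclidean vector bundle $F\to B$, the fibre product of $E$ with the disc bundle of $F$, with corners rounded, is
$$E_F=\{(e,v)\in E\times_BF\mid h(e)+|v|^2\le\max h\}.$$
Suppose that $E_F$ is isomorphic to the disc bundle of a vector bundle $F'$. After adding trivial summands to $F$ and $F'$, we may assume that the fibres have dimension at least $\dim B+2$.

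Let $W\subset E_F$ be the complement of a small open sublevel set of $h+|v|^2$. The removed set is a tubular neighbourhood of a section. Every section in the interior of a linear disc bundle is fibre-wise isotopic to the zero section. By isotopy extension and uniqueness of tubular neighbourhoods, we get $W\cong S(F')\times[0,1]$. So $W$ has a fibre-wise function without critical points, and $\xi$ is null-homotopic by Theorem 3.3.

Now compute $\xi$ from the framed function $h+|v|^2$. Its critical points and connecting flow lines lie in $\{v=0\}$, and they are locally constant for the flat structure of $E$. Thus $\xi$ assigns to each small simplex of $B$ the constant complex of Proposition 3.2, with an order contained in the order by degree. These complexes are identified along faces by the flat structure.

Refining all orders to the order by degree is a natural transformation of functors to $\overline{\mathcal C}$. It shows that $\Phi\circ\xi$ is homotopic to
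$$B\longrightarrow BC_5\xrightarrow{\ \beta_u\ }\overline{\mathcal C}.$$
By (1) we get $\xi^*\Phi^*\tau_2=-x_0^2\in H^4(B;\mathbb F_5)$. This class is non-zero because $m\ge2$, which is a contradiction. ∎

**3.4. Remark.** If $F$ is complementary to the vertical tangent bundle along the minimum, then $E_F$ is a non-trivial disc bundle with trivial vertical tangent bundle. It still has only handles of index at most two.

## 4. The Andrews–Curtis complex

We now turn to presentations. No Morse theory is needed in this section. Let $S$ be a finite set with $n\ge2$ elements, and let $F(S)$ be the free group on $S$.

**4.1. Definition.** A vertex of the simplicial complex $AC(S)=AC_n$ is a set $r$ of $n$ conjugacy classes whose union generates $F(S)$. A finite non-empty set $\sigma$ of vertices is a simplex if the elements of each $r\in\sigma$ can be numbered $r_1,\dots,r_n$ such that, for all $r,r'\in\sigma$ and all $i$, the classes $r_i$ and $r'_i$ have the same image in
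$$F(S)/\langle\!\langle r_1,\dots,r_{i-1}\rangle\!\rangle .$$
Such a numbering is called *admissible*.

For $S\subset S'$, adding the letters of $S'\setminus S$ as relators embeds $AC(S)$ in $AC(S')$. Let $AC$ be the union of the $AC(S)$, where $S$ runs through the finite subsets of a countably infinite set $\Omega$. The group $\Sigma_\Omega$ of all permutations of $\Omega$ acts on $AC$.

**4.2. Remark.** Every edge is a sequence of Andrews–Curtis moves: change $r_n$ first, then $r_{n-1}$, and so on. Conversely, multiplying one relator by a conjugate of another one, or of its inverse, gives an edge. A relator is inverted along the edge path
$$\{a,b\},\quad\{a,ba\},\quad\{b^{-1},ba\},\quad\{b^{-1},a\}.$$
So $\pi_0AC_n$ is the set of Andrews–Curtis classes in rank $n$, and $AC$ is connected iff the stable conjecture holds.

Let $\mathcal Q$ be the poset of pairs $(S,\sigma)$ with $\sigma$ a simplex of $AC(S)$, ordered by inclusion in both entries. Its projection to the poset of simplices of $AC$ is equivariant. It is a homotopy equivalence by Quillen's fibre lemma. Indeed, the fibre $\{(S,\sigma')\mid\sigma'\supset\sigma\}$ deformation retracts to the directed set of all pairs $(S,\sigma)$. Hence the Grothendieck construction $\mathcal Q\rtimes\Sigma_\Omega$ is a model for the homotopy orbit space $AC_{h\Sigma_\Omega}$.

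**4.3. Proposition.** *Taking exponent sums defines a functor $\Psi\colon\mathcal Q\rtimes\Sigma_\Omega\to\overline{\mathcal C}$.*

*Proof.* Fix $(S,\sigma)$ and an admissible numbering. Each $r\in\sigma$ gives a basis $[r_1],\dots,[r_n]$ of $\mathbb Z^S$. For $r,r'\in\sigma$, the matrix expressing the $[r'_i]$ in terms of the $[r_j]$ is unipotent triangular. So $r_i\mapsto r'_i$ is the only bijection $r\to r'$ for which all the corresponding matrix entries are non-zero. The set $R(\sigma)$ of *threads* $(r_i)_{r\in\sigma}$ is therefore independent of the numbering.

For distinct threads, put $\beta\prec\alpha$ if $[r_\beta]$ occurs in the expansion of $[r'_\alpha]$ for some $r,r'\in\sigma$, and take the transitive closure. This is a partial order, because it is contained in the order of any admissible numbering.

Let $P$ consist of $S$ in degree $1$ and $R(\sigma)$ in degree $2$, with every letter preceding every thread. For $r\in\sigma$, let $(d_r)_{\alpha s}$ be the exponent sum of $s$ in $r_\alpha$. Then $d_r\in D(P)$, and the base change matrices above conjugate the various $d_r$ within $U(P)$. Put $\Psi(S,\sigma)=(P,[d_r])$.

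Enlarging $\sigma$ keeps the threads and refines their order. Enlarging $S$ by a letter $s$ adds a pair, consisting of $s$ and the thread through the relator $s$, with the differential of Definition 1.1. Both operations give morphisms of $\overline{\mathcal C}$. They are compatible with composition and with renaming letters. ∎

**4.4. Proposition.** *The map $AC\to AC_{h\Sigma_\Omega}$ is an isomorphism in homology.*

*Proof.* The group of all permutations of an infinite set is acyclic, by de la Harpe and McDuff [HM]. By the Serre spectral sequence, it suffices to show that $\Sigma_\Omega$ acts trivially on $H_*(AC)$.

Let $j\colon S\to\Omega$ be an injection with $jS\cap S=\emptyset$. Put $\Delta=\{j(s)s^{-1}\mid s\in S\}$ and $S^{-1}=\{s^{-1}\mid s\in S\}$. Consider the maps from $AC(S)$ to $AC(S\cup jS)$ given on vertices by
$$f_0(r)=r\cup jS,\qquad f_1(r)=r\cup\Delta,\qquad f_2(r)=jr\cup\Delta,\qquad f_3(r)=jr\cup S^{-1}.$$
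For every simplex $\sigma$, each set $f_i(\sigma)\cup f_{i+1}(\sigma)$ is a simplex:

- For $i=0$, number the elements of $r$ first. Modulo these, $\Delta$ becomes $jS$.
- For $i=1$, number $\Delta$ first. Modulo $\Delta$, the relators $jr$ become $r$.
- For $i=2$, number the elements of $jr$ first. Modulo these, $\Delta$ becomes $S^{-1}$.

So the maps $f_i$ are simplicial, and consecutive ones are contiguous.

By Remark 4.2 there is an edge path from $S^{-1}$ to $S$ in $AC(S)$. For each edge $\{v,v'\}$ of this path, the maps $r\mapsto jr\cup v$ and $r\mapsto jr\cup v'$ are contiguous. Altogether, the inclusion $AC(S)\to AC$ is homotopic to the map induced by $j$.

Given $g\in\Sigma_\Omega$, choose $j$ with image disjoint from $S\cup gS$. Apply the above to $(S,j)$ and to $(gS,jg^{-1})$. It follows that $g|_{AC(S)}$ is homotopic to the inclusion. Since every homology class comes from some $AC(S)$, the action on homology is trivial. ∎

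*Proof of Theorem B.* Let $S_0=\{s_0,\dots,s_4\}\subset\Omega$, and let $C_5\subset\Sigma_\Omega$ permute these letters cyclically. By Theorem 3.1, the classes of $w_0,\dots,w_4$ form a vertex $w$ of $AC(S_0)$, and this vertex is fixed by $C_5$. The resulting composite
$$BC_5\longrightarrow\mathcal Q\rtimes\Sigma_\Omega\xrightarrow{\ \Psi\ }\overline{\mathcal C}$$
is $\beta_u$, up to transposing $u$. By (1), $\Psi^*\tau_{2k}\ne0$ for odd $k$. By Proposition 4.4, its restriction to $H^{4k}(AC;\mathbb F_5)$ is non-zero. Taking $k=2j+1$ proves the first claim.

Now let $S\supset S_0$, and suppose that the reduced homology of $AC(S)$ vanishes in degrees at most $4$. Then $H^4(BC_5)\to H^4(AC(S)_{hC_5})$ is an isomorphism, so any two fixed vertices induce the same map $H^4(AC(S)_{hC_5})\to H^4(BC_5)$. The fixed vertex $w\cup(S\setminus S_0)$ pulls $\Psi^*\tau_2$ back to $-x_0^2$. The standard presentation $S$ pulls it back to $0$, by Corollary 2.3 for the unit $1$. This contradiction proves the second claim. ∎

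**4.5. Remark.** The classes of Theorem B live on the component of $w$. If this is not the component of the standard presentation, then the stable Andrews–Curtis conjecture already fails in degree zero.

Our obstruction uses only exponent sums modulo $11$. So, unlike the invariant of [SC], it persists when cells of higher dimension are allowed. We do not know whether the real torsion classes of Igusa and Klein can be non-zero on a disc bundle with handles of index at most two, nor whether Theorem B holds at primes other than $5$. For a prime $\ell\ge7$, it would suffice to find a cyclic presentation of the trivial group on $\ell$ generators for which the sum in Corollary 2.3 is non-zero.
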